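\documentclass[12pt]{article}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\textit{\alph*}),itemsep=0ex}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thing}[thm]{}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Img}{Img}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
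\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\mr}{\mathrm}
\newcommand{\ol}{\overline}
\newcommand{\ceq}{\coloneqq}

\title{\large\textbf{From Zariski density at one prime to open adelic image on Shimura varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $\rho\colon\Gal_k\to G(\A_f)$ be the representation attached to a point of the Shimura variety over a number field $k$. Assume that the $\ell$-adic component of $\rho$ has Zariski-dense image for one prime $\ell$. We prove that $\Img(\rho)$ contains the image of an open subgroup of $G^{\mr{sc}}(\A_f)$. Thus $\ell$-Galois-generic points are Galois-generic on every Shimura variety. Cadoret and Kret proved this for Abelian type using the theorems of Faltings. In the remaining cases no motive is known to exist, and we use instead a transcendence argument with modular forms.
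\end{abstract}

\section{Introduction}

Conventions are collected in \S\ref{subsec:notation}.

\subsection{Background}

\begin{thing}\label{thing:rho}
Let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $\Sh=\varprojlim_K\Sh_K$ be its Shimura variety at infinite level. Fix $x\in\Sh(\ol\Q)$, a neat level $K$, and a number field $k$ over which the image of $x$ in $\Sh_K$ is defined. The formula $\sigma(x)=x\rho(\sigma)$ defines a continuous homomorphism
\[
\rho=(\rho_\ell)_\ell\colon\Gal_k\to K\subseteq G(\A_f).
\]
Let $M_\ell\subseteq G_{\Q_\ell}$ be the Zariski closure of $\Img(\rho_\ell)$. Conjecturally $\rho$ comes from a motive. One therefore expects that $M_\ell$ does not depend on $\ell$ and that, as in Serre's theorem on elliptic curves \cite{serre}, the adelic image is about as large as the $M_\ell$ permit.
\end{thing}

\begin{question}\label{question}
Suppose $M_{\ell_0}=G_{\Q_{\ell_0}}$ for one prime $\ell_0$. Is $M_\ell=G_{\Q_\ell}$ for every $\ell$? Is $\Img(\rho)$ open in the adelic monodromy group of the Shimura variety?
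\end{question}

\noindent
In the terminology of Cadoret--Kret, this asks whether an $\ell_0$-Galois-generic point is Galois-generic. They proved that it is when $(G,X)$ is of Abelian type \cite[Theorem A]{CK}; their proof depends on Faltings' theorems for Abelian varieties.

For the other Shimura varieties, among them those of type $\mr E_6$ and $\mr E_7$, Klevdal--Patrikis \cite{KP} proved that the $\rho_\ell$ are compatible. Huryn--Zhang \cite{HZ} deduced that Zariski density at a suitable finite set of primes implies Zariski density at a set of primes of Dirichlet density $1$. Their argument applies to abstract compatible collections, for which infinitely many exceptional primes can really occur \cite[Counterexample 10.4]{LP}. An answer to Question \ref{question} must therefore use the geometry of $\Sh$.

\subsection{Main result}

\begin{mainthm}[Theorem \ref{thm:main} below]\label{thm:A}
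In the setting of \eqref{thing:rho}, suppose $M_{\ell_0}=G_{\Q_{\ell_0}}$ for one prime $\ell_0$. Then $\Img(\rho)$ contains the image of a compact open subgroup of $G^{\mr{sc}}(\A_f)$. In particular, $M_\ell=G_{\Q_\ell}$ for every $\ell$, and $\Img(\rho_\ell)$ contains the image of $G^{\mr{sc}}(\Z_\ell)$ for all but finitely many $\ell$.
\end{mainthm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item
By strong approximation, the geometric monodromy group of a component of $\Sh_K$ is commensurable with the image of a compact open subgroup of $G^{\mr{sc}}(\A_f)$. So both parts of Question \ref{question} have a positive answer. The statement for non-adjoint data follows by taking commutators.
\item
On the proof: the main task is to exclude reductive subgroups $H$ of maximal rank, such as $\mr A_7\subseteq\mr E_7$. Suppose $\rho_\ell$ lands in $H$, if only modulo $\ell$. After a totally real base change, the Hecke translates of $x$ by $H$ lie $p$-adically near a special subvariety, for a fixed prime $p$. On a congruence cover this subvariety has small degree compared with the ambient variety. We use this to put many translates on a hypersurface of degree $(\log\ell)^{O(1)}$, which a zero estimate forbids.
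\item
Xie--Yang \cite{XY} recently deduced Faltings' isogeny theorem from Tate's by reducing Galois orbits of torsion points modulo $p$, and our use of Hecke translates is in the same spirit. Passing to covers in order to gain in a determinant argument is an idea of Ellenberg--Lawrence--Venkatesh \cite{ELV}. The zero estimate combines Ax--Schanuel with multiplicity bounds, as in Binyamini--Daw \cite{BD}. Parabolic subgroups are handled by Serre's method \cite{serre}.
\item
The recent inputs are the integral models of \cite{BST,MY} and the compatibility theorems of \cite{KP,HKKP}. We obtain no bound on the index of the open subgroup.
\end{enumerate}
\end{rmk}

\subsection{Application to specializations}

The first part of the following strengthens the application to Shimura varieties in \cite{HZ}.

\begin{cor}
Let $Y\subseteq\Sh_K$ be a smooth, geometrically connected, locally closed subvariety over a number field, of positive dimension, whose geometric monodromy is Zariski-dense in $G$.
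\begin{enumerate}
\item For some $d$, infinitely many closed points of $Y$ of degree $\leq d$ satisfy the conclusion of Theorem \ref{thm:A}.
\item If $Y$ is a curve, then for every $d$ all but finitely many closed points of degree $\leq d$ do.
\end{enumerate}
\end{cor}

\begin{proof}
The corresponding statements for Zariski density at one prime are in \cite[\S10.6]{serre-mw} and \cite[Theorem 1.1]{CT}. Apply Theorem \ref{thm:A}.
\end{proof}

\subsection{Notation}\label{subsec:notation}

\begin{enumerate}
\item $C$ and $c$ denote large and small positive constants, which may change from line to line. ``Almost all'' means all but finitely many.
\item $\fg$ is the Lie algebra of $G$, and $G^{\mr{sc}}$ is its simply connected cover. Over a finite field $\kappa$, the image of $G^{\mr{sc}}(\kappa)$ is written $G(\kappa)^+$. A semisimple element is \textit{strongly regular} if its centralizer is a torus.
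\item We fix a $K$-stable lattice in $\fg$. For $g\in G(\A_f)$, the \textit{denominator} $D(g)$ is the least positive integer such that $D(g)\Ad(g)^{\pm1}$ is integral.
\item Complex points of $\Sh$ are written $[h,g]$ with $h\in X$ and $g\in G(\A_f)$.
\end{enumerate}

\subsection{Outline of the paper}

In \S\ref{sec:padic} we bound the size and the ramification of Hecke translates, uniformly in $\ell$. In \S\ref{sec:special} we connect $x$ to a special point $p$-adically. The transcendence argument is in \S\ref{sec:reductive}, and Theorem \ref{thm:A} is proved in \S\ref{sec:main}.

\section{Uniform $p$-adic estimates}\label{sec:padic}

In \S\S\ref{sec:padic}--\ref{sec:reductive}, $G=\Res_{E|\Q}G_0$, where $E$ is totally real and $G_0$ is absolutely simple and adjoint of type $\mr D_n$ ($n\geq4$), $\mr E_6$ or $\mr E_7$. In this section we assume only that $x$ has trivial stabilizer in $G(\A_f)$.

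\subsection{Forms and integral models}

\begin{thing}\label{thing:forms}
The adjoint representation defines a filtered flat bundle $\cV$ with $\Fil^1\cV=\Omega^1$, and $\Z_p$-local systems $\bV_p$. Let $\cL$ be a power of the canonical bundle which is very ample on the Baily--Borel compactification of $\Sh_K$. A \textit{form of weight $w$} is a section of $\cL^w$ on this compactification at some level. The group $G(\A_f)$ acts on forms by $(gs)(z)=s(zg)$.

Fix a $k$-rational trivialization of the fibre of $\cL$ at $x$. For a form $s$ defined over $k$, we then regard $s(xg)\ceq(gs)(x)$ as an algebraic number. It satisfies
\[
\sigma(s(xg))=s(x\rho(\sigma)g)\qquad(\sigma\in\Gal_k).
\]
\end{thing}

\begin{thing}\label{thing:models}
Apertures \cite{GM} are the substitute for $p$-divisible groups with $G$-structure. Over a finite field $\kappa$, an aperture is a \textit{$G$-crystal}: a $G$-torsor over $W(\kappa)$ with a Frobenius whose relative position is the minuscule class $\mu$ of the Shimura datum. (We suppress the sign convention for $\mu$.) The following hold for almost all $p$, where $L$ denotes a $p$-adic field.
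\begin{enumerate}
\item
A fixed smooth model of $\Sh_K$ carries a finite \'etale extension of the prime-to-$p$ tower, with its $G(\A_f^p)$-action. Its $p$-adic completion has a formally \'etale, Hecke-invariant map to the stack of apertures, whose \'etale realization is the canonical $K_p$-local system. An $L$-point is integral if and only if its $p$-adic representation is crystalline. See \cite[\S1]{MY} and \cite{BST,KP}.
\item
The \'etale realization identifies apertures over $\mathcal O_L$ with crystalline $K_p$-valued representations of Hodge type $\mu$ \cite{IKY,MY}.
\item
If $L$ has ramification index $2$, lifts of a $G$-crystal to $\mathcal O_L$ correspond to lifts of its Hodge filtration. The resulting filtered isocrystal is that of the \'etale realization \cite{GM,IKY}.
\end{enumerate}
Moreover, for almost all places $v\mid p$ of $k$, the semisimple class of $\rho_\ell(\Frob_v)$ is defined over $\Q$, is independent of $\ell\neq p$, and agrees with that of the crystalline Frobenius \cite{KP,HKKP}.
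\end{thing}

\subsection{Arbitrary primes}

At the remaining primes we work on the generic fibre. Part (\textit a) below is closely related to the intrinsic norms of \cite{PST}.

\begin{prop}\label{prop:bad}
Let $u\mid p$ be any finite place of $k$. Fix a continuous $u$-adic norm on the canonical extension of $\cV$ to a smooth toroidal compactification of $\Sh_K$.
\begin{enumerate}
\item For all $z\in\Sh(\ol{k_u})$ and $g\in G(\A_f)$, the Hecke isomorphism $\cV_z\to\cV_{zg}$ has norm at most $C|D(g)|_p^{-1}$.
\item Some higher ramification group of $\Gal_{k_u}$, in the upper numbering, lies in the kernel of $\rho_\ell$ for every $\ell\neq p$.
\end{enumerate}
\end{prop}

\begin{proof}[Step 1: the period matrix]
Cover the compactification by finitely many affinoids $U$ with the following properties. Each lies in an affine open on which $\cV$ has a basis adapted to $\Fil$. Each has a toric chart given by algebraic functions $z_1,\dots,z_d$, which are units or equations of boundary divisors. Let $\widetilde U\to U$ be a log affinoid perfectoid Galois cover, with group $\Pi$ and ring $R\supseteq\CC_p$, which trivializes $\bV_p$ and contains all roots of the $z_i$.

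Put $\B\ceq\B_{\mr{dR}}^+(R)$. The structural period ring is $\B[[Y_1,\dots,Y_d]]$, where $Y_i=\log(z_i/[z_i^\flat])$. An element $\gamma\in\Pi$ sends $Y$ to $Y-b(\gamma)t$, with $b(\gamma)\in\Z_p^d$. The de Rham comparison of \cite[Theorems 3.2.12 and 5.3.1]{DLLZ} is horizontal and Hecke-equivariant. It expresses a basis of $\bV_p$ in the basis of $\cV$ by a matrix $P(Y)\Omega$. Here $P$ is the fundamental solution of the connection with $P(0)=1$, and $t\Omega^{\pm1}$ has entries in $\B$. If $r(\gamma)\in\GL(\Z_p)$ denotes the action on $\bV_p$, then
\begin{equation}\label{eq:equivariance}
\gamma(\Omega)=P(b(\gamma)t)\,\Omega\,r(\gamma).
\end{equation}

Let $\xi$ generate the kernel of $\mr A_{\inf}\to\mathcal O_{\CC_p}$. Let $\|\cdot\|_n$ be the norm on $\B/\xi^n$ whose unit ball is the image of $\mr A_{\inf}(R)$, and define it likewise on $\B[[Y]]/(\xi,Y)^n$. Call a family of elements \textit{convergent} if its members satisfy $\|\cdot\|_n\leq C^n$ for a single $C$. By the method of majorants, convergence is preserved by ring operations, by inverting elements whose reductions have bounded inverses, by substitution, by solving integrable linear differential equations, and by the implicit function theorem. Thus $(t/\xi)^{\pm1}$, the $z_i=[z_i^\flat]e^{Y_i}$, each regular function on our affine open, and $P$ are convergent.
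\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 2: $t\Omega^{\pm1}$ is convergent]
Let $\chi$ be the cyclotomic character. For $n\neq0$ and $a\in R$ we have Tate's estimate
\begin{equation}\label{eq:tate}
|a|\leq C|n|_p^{-1}\sup_{\gamma\in\Pi}|\chi(\gamma)^n\gamma(a)-a|.
\end{equation}
Indeed, $|a|$ can be computed above the finitely many Shilov points of $U$. Their completed residue fields are discretely valued. Over such a field, the Ax--Sen--Tate theorem reduces \eqref{eq:tate} to the completed cyclotomic extension, where it follows from the normalized traces; see \cite{hyodo}.

Put $\Omega'\ceq t\Omega$ and $a_n\ceq\|\Omega'\|_n$. Write $\Omega'=\Omega_n+\xi^nA$, where $\Omega_n$ has entries of norm at most $a_n$ in $\mr A_{\inf}(R)[1/p]$. For the action $\gamma*Z\ceq\chi(\gamma)^{-1}\gamma(Z)r(\gamma)^{-1}$, equation \eqref{eq:equivariance} and the convergence of $P$ give
\[
\|\gamma*(\xi^nA)-\xi^nA\|_{n+1}
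=\|\gamma*\Omega_n-P(b(\gamma)t)\Omega_n\|_{n+1}
\leq\max_{i\leq n}C^{n+1-i}a_i.
\]
Modulo $\xi^{n+1}$, the rows of $\xi^nA$ lie in $\bV_p^\vee\otimes R(n-1)$. The Hodge--Tate filtration of this module has graded pieces which are sums of $R(n-2)$, $R(n-1)$ and $R(n)$. So for $n\geq3$, three applications of \eqref{eq:tate} give
\[
a_{n+1}\leq C\,|n(n-1)(n-2)|_p^{-1}\max_{i\leq n}C^{n+1-i}a_i.
\]
Since $|n!|_p^{-1}\leq p^n$, the $a_n$ grow at most geometrically. The Killing form then gives the same for $t\Omega^{-1}$.
\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 3: specialization]
Let $z'=zg$, and choose points above $z$ and $z'$ in the covers $\widetilde U$. Specializing at $z$ sends $Y$ to some $Y_z\in(\xi\mr B_{\mr{dR}}^+)^d$, and sends a regular function to its value in $\ol{k_u}\subseteq\mr B_{\mr{dR}}^+$. Let $g_{\mr{dR}}\in\GL(\ol{k_u})$ and $g_{\mr{et}}\in\GL(\Q_p)$ be the matrices of the Hecke isomorphisms. Then
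\begin{equation}\label{eq:hecke}
P_{z'}(Y_{z'})^{-1}g_{\mr{dR}}=\Omega_{z'}\,g_{\mr{et}}\,\Omega_z^{-1}P_z(Y_z)^{-1}.
\end{equation}
Thus $g_{\mr{dR}}$ is the reduction modulo $\xi$ of $t^{-2}(t\Omega_{z'})g_{\mr{et}}(t\Omega_z^{-1})$. This proves (\textit a).

Now take $z=x$ and let $g$ vary in $G(\A_f^p)$, so that $g_{\mr{et}}\in\GL(\Z_p)$. The fixed vector $Y_x$ is convergent, so the matrices \eqref{eq:hecke} form a convergent family. Since $g_{\mr{dR}}$ preserves $\Fil$ and has bounded inverse, the affine coordinates of the flags $P_{z'}(Y_{z'})^{-1}\Fil$ form a convergent family too. The derivative of $Y\mapsto P(Y)^{-1}\Fil$ is the logarithmic Kodaira--Spencer map, which is left invertible over $U$. By the implicit function theorem the $Y_{z'}$ form a convergent family, and hence so do the algebraic coordinates of the points $z'$.

By Colmez \cite{colmez}, a convergent family of elements of $\ol{k_u}$ is fixed by one higher ramification group. An element $\sigma$ of that group fixes the image of every $xg$ in $\Sh_K$. As $x$ has trivial stabilizer, $\rho_\ell(\sigma)$ lies in a compact normal subgroup of $G(\Q_\ell)$ for each $\ell\neq p$. Such a subgroup is trivial, because groups of type $\mr D$ and $\mr E$ are isotropic over non-archimedean local fields.
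\end{proof}

\begin{lem}\label{lem:size}
Let $f$ be a cusp form of level $K$ defined over $k$. There is an integer $C$ such that, for all $g\in G(\A_f)$, the number $CD(g)^Cf(xg)$ is an algebraic integer and every complex conjugate of $f(xg)$ has absolute value at most $C$.
\end{lem}

\begin{proof}
Conjugates of Shimura varieties are Shimura varieties, and cusp forms are bounded for the Hecke-invariant Petersson metric. This gives the archimedean bound. Proposition \ref{prop:bad}(\textit a) handles any finite set of finite places.

At almost all places, $x$ and $f$ are integral, and then $xg$ is integral by (\ref{thing:models}.\textit a). The maps $D(g)\Ad(g)^{\pm1}$ are morphisms of crystalline lattices. By the functoriality of Breuil--Kisin modules \cite{kisin06}, they preserve the de Rham lattices. They therefore preserve $\Fil^1$ of these lattices, which are the cotangent spaces of the model.
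\end{proof}

\section{A special point near $x$}\label{sec:special}

From now on $M_{\ell_0}=G_{\Q_{\ell_0}}$. Then $x$ has Mumford--Tate group $G$, since an open subgroup of $\Img(\rho)$ is conjugate into the adelic points of that group. In particular $x$ has trivial stabilizer.

\subsection{Lifting up to isogeny}

\begin{thing}\label{thing:v}
Enlarge $k$ so that it splits $G$. Choose a place $v$ of degree one over a prime $p\geq5$ as in \eqref{thing:models}, at which $x$ is integral, such that all positive powers of $\rho_{\ell_0}(\Frob_v)$ are strongly regular. The last condition holds on a nonempty open subset of $\Img(\rho_{\ell_0})$, so there are infinitely many choices. Let $\gamma\in G(\A_f^p)$ be the Frobenius element. By compatibility, the positive powers of each $\gamma_\ell$, and of the crystalline Frobenius, are strongly regular. The group $G_{\Q_p}$ is split. ``Reduction'' will mean reduction at $v$ in the prime-to-$p$ tower.
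\end{thing}

\noindent
Let $\kappa$ be a finite field of characteristic $p$, and put $W\ceq W(\kappa)$ and $L\ceq W[1/p](\sqrt p)$. Call the elements of $G(W[1/p])/G(W)$ \textit{lattices}. If lattices $m,n$ have relative position $\mu$, then $n$ determines a flag in the reduction of $m$. Let $\mathbf D(m,n)$ be the set of flags over $L$ which reduce to it.

\begin{lem}\label{lem:discs}
Suppose $(m,n)$ and $(m',n')$ have relative position $\mu$, and $(m,m')$ has the same relative position as $(n,n')$. Then $\mathbf D(m,n)$ meets $\mathbf D(m',n')$.
\end{lem}

\begin{proof}
As $\mu$ is minuscule, each of the pairs $(m,n)$ and $(m',n')$ lies in a closed facet of the building. So all four lattices lie in one apartment. Identify them with cocharacters:
\[
m=0,\qquad n=\mu_1,\qquad m'=\delta+\mu_1,\qquad n'=\delta+\mu_1+\mu_2.
\]
Both $\mu_i$ lie in the class $\mu$, and $\delta+\mu_1$ is Weyl-conjugate to $\delta+\mu_2$. Choose positive roots making $\delta$ dominant. If $\mu_i'$ is the conjugate of $\mu_i$ under the Levi subgroup $Z_G(\delta)$ that is dominant for this subgroup, then $\delta+\mu_i'$ is dominant for $G$. Hence $\mu_1'=\mu_2'$.

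Starting from $\nu_0=\mu_1$, construct roots $\beta_i$ of $Z_G(\delta)$ as follows. If $\nu_{i-1}\neq\mu_2$, the difference is a nonzero element of the coroot lattice of $Z_G(\delta)$, so it pairs to at least $2$ with some root $\beta_i$. Then $\langle\beta_i,\nu_{i-1}\rangle=1$ and $\langle\beta_i,\mu_2\rangle=-1$. Put $\nu_i\ceq\nu_{i-1}-\beta_i^\vee$. For $j<i$ the cocharacter $\mu_2+\beta_j^\vee$ is minuscule, so $\langle\beta_i,\beta_j^\vee\rangle\geq0$. On the other hand,
\[
1\geq\langle\beta_i,\mu_1\rangle=1+\sum_{j<i}\langle\beta_i,\beta_j^\vee\rangle.
\]
So the $\beta_i$ are orthogonal, the process stops, and $\langle\beta_i,m'\rangle=1$ for all $i$.

Let $Q_j$ be the flag whose stabilizer has the roots $\alpha$ with $\langle\alpha,\mu_j\rangle\leq0$. The flag $Q\ceq\prod_iu_{\beta_i}(\sqrt p)\,Q_1$ lies in $\mathbf D(m,n)$. Computing in the commuting copies of $\mr{SL}_2$ attached to the $\beta_i$, we get
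\[
m'(p)^{-1}Q=\prod_iu_{\beta_i}(1/\sqrt p)\,Q_1=\prod_iu_{-\beta_i}(\pm\sqrt p)\,Q_2.
\]
Hence $Q\in\mathbf D(m',n')$.
\end{proof}

\noindent
The next proof follows Kisin's construction of CM lifts \cite[\S2.2]{kisin17} and uses Tate's finiteness argument as in \cite{BST}. General results of this kind, due to Lee and Madapusi, are announced in \cite{MY}.

\begin{prop}\label{prop:cm}
There exist $x_1,y\in\Sh(\ol{k_v})$, an element $g_p\in G(\Q_p)$, and a maximal torus $T\subseteq G$ over $\Q$ such that
\begin{enumerate}
\item $x$ and $x_1$ have the same reduction, and so do $x_1g_p$ and $y$;
\item $y=[h,g]$, where $h$ factors through $T_{\mathbf R}$ and a power of $\gamma$ lies in $g^{-1}T(\A_f^p)g$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m$ be the $G$-crystal of the reduction of $x$ over a finite field $\kappa$, with Frobenius $\varphi$. We enlarge $\kappa$ as needed, replacing $\gamma$ by the corresponding power. By \eqref{thing:v}, the automorphism group of the isocrystal over $\kappa$ is a torus $T_p$ of maximal rank, independent of $\kappa$.

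By a lemma of Langlands--Rapoport (see \cite[\S2.2]{kisin17} and \cite[\S1.1]{KMS}), $T_p$ has a cocharacter in the class $\mu$ whose Galois average is the Newton cocharacter. The filtration it defines is weakly admissible, since the Harder--Narasimhan filtration is $T_p$-stable. It gives a crystalline representation on which $T_p(\Q_p)$ acts. This representation is $G(\Q_p)$-valued by \cite[Proposition 1.20]{RZ}, and $K_p$-valued after a finite extension. Let $\mathcal Q$ be the corresponding aperture. Its special fibre is a second lattice $m'$ in our isocrystal.

Since $G_{\Q_p}$ is split, $\varphi$ preserves relative positions, and Lemma \ref{lem:discs} applies with $n=\varphi^{-1}m$ and $n'=\varphi^{-1}m'$. By \eqref{thing:models}, the flag it provides defines a point $x_1$ with the same reduction as $x$, and also a lift of $m'$. The two Galois representations have the same filtered isocrystal, so the second is that of a Hecke translate $x_1g_p$. This translate is integral. Its reduction $\bar y$ has crystal $m'$ and Frobenius element $\gamma$. Let $y$ be the lift of $\bar y$ with aperture $\mathcal Q$.

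By compatibility, the centralizer of $\gamma_r$ is a split torus for some prime $r\neq p$. Choose $a$ in it with $|\alpha(a)|\neq1$ for all roots $\alpha$. The points $\bar ya^i$ are $\kappa$-rational at level $K$, so $\bar ya^i=\bar ya^je$ for some $i\neq j$ and $e\in K^p$. Applying Frobenius shows that $e$ commutes with $\gamma$. Thus $b\ceq a^jea^{-i}$ fixes $\bar y$ and commutes with $\gamma$, and the positive powers of $b_r$ are regular.

The element $b$ acts on $m'$ by an automorphism defined over a finite field, hence by an element of $T_p(\Q_p)$. This element lies in a compact subgroup, so a power of it acts on $\mathcal Q$. Therefore a power of $b$ fixes $y$ modulo $K_p$. Writing $y=[h,g]$, we find an element of $G(\Q)$ which fixes $h$ and agrees away from $p$ with a power of $gbg^{-1}$. Its connected centralizer is the required $T$.
\end{proof}

\begin{thing}\label{thing:normalize}
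Replacing $x$ by a prime-to-$p$ translate only conjugates $\rho$. So we assume from now on that $g\in G(\Q_p)$ in Proposition \ref{prop:cm}, and we write $T=\Res_{E|\Q}T_0$.
\end{thing}

\subsection{A Schwarz lemma}

Let $F|E$ be totally real and put $\bG\ceq\Res_{F|\Q}G_{0,F}$. This group has a Shimura datum containing $(G,X)$. Fix a compact open subgroup $\bK_p\supseteq K_p$ of $\bG(\Q_p)$. Norms of forms on $\Sh(\bG)$ refer to a fixed $v$-adic norm on $\cL$ at one level.

\begin{lem}\label{lem:schwarz}
There is a finite set $\mathcal Y\subseteq yG(\Q_p)$ with the following property. If a $\bK_p$-invariant form $s$ of weight $w$ on $\Sh(\bG)$ vanishes to order $m$ at the points of $\mathcal Y$, then
\[
\|s(x)\|\leq C^we^{-cm}\sup\|s\|.
\]
The constants do not depend on the level of $s$.
\end{lem}

\begin{proof}
The residue discs of $x$ and $y$ in $\Sh_K$ are open polydiscs, and they lift to the whole prime-to-$p$ tower. In the second, take closed polydiscs $\Delta\subsetneq\Delta'$ of radii $r<r'$, centred at $y$ and containing $x_1g_p$. The Hecke correspondence of $g_p^{-1}$ gives a finite \'etale cover $\widetilde\Delta\to\Delta'$ and an \'etale map from $\widetilde\Delta$ to the tower. Let $\mathcal Y$ represent the image of the fibre over $y$.

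Trivialize $\cL$ on $\Delta'$. By Hecke equivariance $s$ becomes a function on $\widetilde\Delta$, bounded by $C^w\sup\|s\|$. The $i$-th coefficient of its characteristic polynomial over $\Delta'$ vanishes to order $im$ at $y$. Hence $|s|\leq C^w(r/r')^m\sup\|s\|$ above $\Delta$, and in particular on a fixed small polydisc around $x_1$. Now apply the three-circles theorem on the line through $x_1$ and $x$ in their common residue disc.
\end{proof}

\section{Reductive subgroups of maximal rank}\label{sec:reductive}

\subsection{Statement and setup}

Let $H$ be a connected reductive group over $\ol\Q$ with $T_0\subsetneq H\subsetneq G_0$. Fix a root $\beta$ of $H$, and let $H_\beta$ be generated by the root groups of $\pm\beta$. As $T(\mathbf R)$ is compact, every complex conjugation acts by $-1$ on the roots. So $H$ and $H_\beta$ are defined over a totally real Galois extension $F_1|E$. For a prime $\lambda$ of $F_1$, write $\rho_\lambda\colon\Gal_k\to G_0(F_{1,\lambda})$ for the corresponding component of $\rho$.

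\begin{thm}\label{thm:key}\mbox{}
\begin{enumerate}
\item If $\lambda\nmid p$, then $\rho_\lambda$ maps no open subgroup of $\Gal_k$ into $H$.
\item For each $e$, there are only finitely many $\lambda$ such that $\rho_\lambda\bmod\lambda$ maps a subgroup of index at most $e$ into $H$.
\end{enumerate}
\end{thm}

\noindent
We suppose that one of these fails and treat the two cases together. In case (\textit a), $\lambda$ is fixed and $n$ is an integer tending to infinity; we enlarge $F_1$ so that $T_0$ splits at $\lambda$. In case (\textit b), $n=1$ and $\lambda$ tends to infinity. Put $q\ceq(\mr N\lambda)^n$. Constants are independent of $q$.

\begin{thing}\label{thing:F}
Fix $N$ large in terms of $\dim G_0$. By weak approximation, choose a totally real $S_N$-extension of $F_1$, unramified at $\lambda$ in case (\textit a). We also require that it be ramified at exactly one of the primes above some prime of $E$ which splits completely in $F_1$. Let $F$ be the subfield corresponding to the action on unordered pairs. It has two properties.
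\begin{enumerate}
\item
\textit{Every field $F'$ with $E\subseteq F'\subsetneq F$ lies in $F_1$.} Otherwise $F'F_1=F$, because the action is primitive. Then $F|F'$ is Galois, and a nontrivial element of $\Gal(F_1|E)$ preserves the ramification of $F|F_1$. This contradicts our choice.
\item
\textit{The primes $\lambda_0,\lambda_1,\dots$ of $F$ above $\lambda$ can be numbered so that their relative degrees satisfy $\sum_{i\geq2}f_i>2f_1\dim G_0$.} Indeed, a permutation has at least $(N-1)/2$ orbits on pairs, so we can take $f_0,f_1\leq2N$.
\end{enumerate}
We will raise the level at $\lambda_0$ and take Hecke translates at the other $\lambda_i$.
\end{thing}

\begin{thing}\label{thing:level}
Put $\bG\ceq\Res_{F|\Q}G_{0,F}$. The centralizer of $G$ in $\bG$ is trivial, so $x$ has trivial stabilizer in $\bG(\A_f)$, and \S\ref{sec:padic} applies to $\bG$. For a prime $\fq$ of $F$, let $\cG_\fq$ be the image of $G_0^{\mr{sc}}(F_\fq)$. These groups preserve the connected components of $\Sh(\bG)$. Fix an auxiliary prime $\fr$ at which $G_0$ is split, not dividing $p$ or $\mr N\lambda$.

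Choose a neat level $\bK=\prod\bK_\fq$ containing $K_p$. We take $\bK_\fr$, and in case (\textit a) the $\bK_{\lambda_i}$, to be small principal congruence subgroups. Let $S$ be the geometric component of $\Sh_\bK(\bG)$ containing $x$, and put $d\ceq\dim S$. The image of $\pi_1(S(\CC))$ in the quotient of $\bG(\Q)$ by $\bG^{\mr{sc}}(\Q)$ is finite. So after shrinking $\bK$ at finitely many further primes, we may assume that $\pi_1(S(\CC))\subseteq\cG_\fq$ for almost all $\fq$.

Enlarge $k$ so that $\Img(\rho)\subseteq\bK$. After replacing $\cL$ by a power, fix cusp forms $\phi_0,\phi_1,\dots$ of weight $1$ and level $\bK$, finite in number and defined over $k$, such that the $\phi_i/\phi_0$ generate $\CC(S)$.
\end{thing}

\begin{thing}\label{thing:sigma}
Let $\nu$ be a cocharacter of $H_\beta$ over $F_{1,\lambda}$ which is geometrically conjugate to $\beta^\vee$, and is integral in case (\textit b). Let $\varpi$ be a uniformizer at $\lambda$. For $i\geq1$, let $\Sigma_i\subseteq\cG_{\lambda_i}$ be the set of conjugates of $\nu(\varpi)^n$ under $H\cap\bK_{\lambda_i}$, and put $\Sigma\ceq\prod_{i\geq1}\Sigma_i$. Counting modulo $\bK$ on the right, we have
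\[
\#\Sigma_i\geq cq^{f_i},\qquad D(g)\leq q^C\quad(g\in\Sigma).
\]

Let $\mathfrak S\subseteq\Gal_k$ be the subgroup which violates Theorem \ref{thm:key}. Then
\begin{equation}\label{eq:stable}
\rho(\mathfrak S)\,\Sigma\,\bK=\Sigma\,\bK.
\end{equation}
This is clear in case (\textit a). In case (\textit b), the weights of $\nu$ outside $H_\beta$ are $0$ and $\pm1$. So the principal congruence subgroup of level $\lambda_i$ is the product of its intersections with $H_\beta$ and with $\nu(\varpi)\bK_{\lambda_i}\nu(\varpi)^{-1}$, which gives \eqref{eq:stable}.
\end{thing}

\subsection{A zero estimate}

\begin{lem}\label{lem:few-special}
A proper special subvariety of $S$ contains at most $Cq^{2\dim G_0}$ points of $x\Sigma$.
\end{lem}

\begin{proof}
Let $\fg_0$ be the Lie algebra of $G_0$. A $\Q$-Lie algebra between $\fg_0$ and $\fg_0\otimes_EF$ is a $\fg_0$-submodule. So it equals $\fg_0\otimes_EF'$ for an $E$-subspace $F'$, which is closed under multiplication and hence a field. Write $x=[\tau,g_x]$. It follows that a proper special subvariety through $xg$ is the image of $X_{F'}\times\{g_xg\}$, where $X_{F'}\ni\tau$ is the domain of $\Res_{F'|\Q}G_0$. By (\ref{thing:F}.\textit a), $F'\subseteq F_1$.

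If the subvariety also contains $xg'$, it is likewise the image of some $X_{F''}\times\{g_xg'\}$. Comparing at a Hodge-generic point gives $b\in G_0(F)$ with $bg_xg\bK=g_xg'\bK$ which conjugates $\fg_0\otimes F'$ to $\fg_0\otimes F''$. The Killing form shows that $F'=F''$, and then $b\in G_0(F')$.

Both $g$ and $g'$ are trivial at $\lambda_0$. So the $\lambda$-component of $g_x^{-1}bg_x$ lies in $G_0(F_{1,\lambda})\cap\bK_{\lambda_0}$. This group acts diagonally at the $\lambda_i$, and a subgroup of index at most $Cq^{2\dim G_0}$ fixes $g\bK$.
\end{proof}

\begin{prop}\label{prop:zero}
For large $q$, a nonzero form on $S$ which vanishes on $x\Sigma$ has weight at least $q^c$.
\end{prop}

\begin{proof}
Let $Y$ be the divisor of the form and $\delta\geq2$ a bound for its weight. Let $\pi\colon\mathcal D\to S(\CC)$ be the uniformization, and view $\tau$ as a point of the compact dual of $\mathcal D$. Put
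\[
\mathcal P\ceq\pi_1(S(\CC))\backslash\{h\in\bG(\CC):h\tau\in\mathcal D\}.
\]
This is an algebraic variety over $S$: it is the fibre over $\tau$ of the map from the standard principal bundle to the compact dual. Let $\mathcal A\subseteq\mathcal P^d$ be the set of $(h_1,\dots,h_d)$ such that the germ of $\bigcap_i(\pi h_i)^{-1}(Y)$ at $\tau$ has positive dimension.

\textit{The set $\mathcal A$ is closed, and its components have total degree at most $\delta^C$ in fixed affine charts.} The flat connection on the principal bundle is algebraic. So the equations of the $(\pi h_i)^{-1}(Y)$ are polynomials of degree $O(\delta)$ in the solutions of a fixed polynomial system of differential equations. By Gabrielov--Khovanskii \cite{GK}, an isolated common zero of $d$ such functions in $d$ variables has multiplicity at most $\delta_1\ceq\delta^C$. Thus $\mathcal A$ is the locus where these equations, together with $\mathfrak m_\tau^{\delta_1+1}$, generate an ideal of colength greater than $\delta_1$. This is a rank condition on a matrix whose size and whose entries' degrees are polynomial in $\delta$. B\'ezout's theorem gives the claim.

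\textit{Each component of $\mathcal A$ is of one of two kinds.} Either some projection to $S$ maps it into a proper special subvariety, or some projection to $S^2$ maps it into a special subvariety which is finite over each factor. To see this, take a point of $\mathcal A$. The $d$-dimensional algebraic set $\{(h_1z,\dots,h_dz)\}$ meets the preimage of $Y^d$, which has codimension $d$, in positive dimension. By the Ax--Schanuel theorem \cite{MPT}, the corresponding germ lies in a proper weakly special subvariety of $S^d$. No coordinate is constant on the germ, and $\bG$ is $\Q$-simple. So Goursat's lemma, applied to the monodromy group, gives one of the two alternatives for our point. There are only countably many special subvarieties, so a single one serves for a whole component.

\textit{Choice of a base point.} Let $S_1\to S$ be a connected congruence cover at $\lambda_1$, of degree at most $Cq^{2f_1\dim G_0}$, on which all the maps $z\mapsto zg\in S$ with $g\in\Sigma_1$ are defined. Put
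\[
V\ceq\{z\in S_1:z\Sigma_1\subseteq Y\}.
\]
This set is cut out by forms of weight at most $\delta$, so it has at most $C\delta^dq^{2f_1\dim G_0}$ isolated points. It contains $x\prod_{i\geq2}\Sigma_i$, which has at least $cq^{2f_1\dim G_0+1}$ points by (\ref{thing:F}.\textit b). By Lemma \ref{lem:few-special}, at most $\delta^Cq^{2\dim G_0}$ of these points $z$ are such that $z\Sigma_1$ meets one of the special subvarieties attached to components of the first kind. So unless $\delta\geq q^c$, we can choose a non-isolated $z\in V$ for which this does not happen.

For this $z$, every tuple $(zg_1,\dots,zg_d)$ with $g_i\in\Sigma_1$ lifts to $\mathcal A$, necessarily to a component of the second kind. On such a component there are $i\neq j$ for which $zg_i$ leaves at most $\delta^C$ possibilities for $zg_j$. Hence $(\#\Sigma_1)^d\leq\delta^C(\#\Sigma_1)^{d-1}$, and again $\delta\geq q^c$.
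\end{proof}

\subsection{Forms on congruence covers}

Say that a form has \textit{complexity} at most $B$ if its weight is at most $B$ and it is a sum of at most $e^B$ monomials in translates $g\phi_i$. Here the $g$ must be prime to $p$, and their denominators must all divide one integer $\leq e^B$.

\begin{lem}\label{lem:deep}
Let $\fq$ be $\fr$, or $\lambda_0$ in case \textup(a\textup). Let $\cU\supseteq\bK_\fq$ be a compact, symmetric, $\bK_\fq$-bi-invariant generating set of $\cG_\fq$, and put $K_j\ceq\bigcap_{g\in\cU^j}g\bK_\fq g^{-1}$. There are $[\bK_\fq:K_j]$ forms of level $K_j$ at $\fq$, of equal weight and complexity $O(j)$, which are linearly independent over $\CC(S)$.
\end{lem}

\begin{proof}
By strong approximation, the cover of $S$ of level $K_j$ through $x$ is Galois with group $\bK_\fq/K_j$. Its function field is generated by the $g(\phi_i/\phi_0)$ with $g\in\cU^j$. Adjoin these one at a time, in order of word length. Each step has bounded degree, because $\cU$ is a finite union of double cosets. The total degree is at most $e^{Cj}$, so only $O(j)$ steps are nontrivial. The resulting monomial basis therefore involves $O(j)$ translates with bounded exponents. Clear denominators.
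\end{proof}

\begin{prop}\label{prop:supply}
Let $\bK'\subseteq\bK$ be obtained by replacing $\bK_{\lambda_0}$ with $K_n$ in case \textup(a\textup), and with the principal congruence subgroup of level $\lambda_0$ in case \textup(b\textup). Let $S'\to S$ be the connected cover of level $\bK'$ through $x$, with group $\Gamma$. There are $\#\Gamma$ forms of level $\bK'$, of equal weight and complexity at most $(\log q)^C$, which are linearly independent on $S'$.
\end{prop}

\begin{proof}
Case (\textit a) is Lemma \ref{lem:deep}. In case (\textit b), $\Gamma$ is the simple group $G_0(\kappa_{\lambda_0})^+$.

We first find one form which $\Gamma$ does not fix. In the Iwahori--Hecke algebra of $\cG_{\lambda_0}$, let $t_0$ belong to the affine node and $t_1$ to its neighbour. In types $\mr D$ and $\mr E$ both nodes are fixed by Frobenius, and $t_0t_1t_0=t_1t_0t_1$. The form $\phi\ceq(1+t_0)\phi_0$ has level $\bK'$ and complexity $O(\log q)$. It is fixed by the parahoric subgroup of the affine node. If $\Gamma$ also fixed $\phi|_{S'}$, then so would $\cG_{\lambda_0}$, and strong approximation would force $\phi|_{S'}=0$. Then $t_0$ and $t_1$ would act on $\phi_0$ by $-1$ and $\mr N\lambda_0$, contradicting the braid relation.

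So linear combinations of the $\Gamma$-translates of $\phi$ give a nonzero equivariant form $\Phi$ on $S'$, with values in a nontrivial irreducible unitary representation $\sigma$ of $\Gamma$. Let $e(z)$ be the orthogonal projector onto the line of $\Phi(z)$. By Schur's lemma its mean over $S'(\CC)$ is the scalar $1/\dim\sigma$. The group $\cG_\fr$ has property (T). Hence averaging over $\cU$ at $\fr$ has norm at most $1-c$ on functions of mean zero in $L^2(S'(\CC))$, uniformly in $\lambda$. After $j=O(\log q)$ such averages, $e$ becomes invertible on a set of positive measure. So for general $z$ the vectors $\Phi(zg)$, $g\in\cU^j$, span $\sigma$.

Let $\psi_a$ be the forms of Lemma \ref{lem:deep} at $\fr$, for this $j$. Consider the $\Gamma$-translates of the traces
\[
\sum_{b\in\bK_\fr/K_j}b(\psi_a\cdot g\phi)\qquad(g\in\cU^j).
\]
They have level $\bK'$ and complexity $O(\log q)$. The matrix $(\psi_a(zb))_{a,b}$ is invertible for general $z$. So, as functions on the fibre $z\Gamma$, these forms span a space containing all matrix coefficients of $\sigma$ or of its dual.

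By Gluck \cite{gluck}, the character of $\sigma$ is at most $\frac{19}{20}\dim\sigma$ in absolute value away from the identity. By orthogonality, $\sigma^{\otimes J}$ contains every irreducible representation of $\Gamma$ for some $J=O(\log q)$. The $J$-fold products of our forms therefore span all functions on $z\Gamma$.
\end{proof}

\begin{lem}\label{lem:jets}
Fix an irreducible subvariety $Z$ of $\Sh_\bK(\bG)$. At any smaller level, let $Z'$ be a component of its preimage, of degree $e$ over $Z$. Vanishing to order $m$ along $Z'$ imposes at most $Ce(w+m)^{2d+1}$ linear conditions on forms of weight $w$, where $C$ depends only on $Z$.
\end{lem}

\begin{proof}
Choose a finite linear projection from the compactification at level $\bK$ to $\mathbf P^d$. For a general choice there is a homogeneous polynomial $\Delta$, not identically zero on the image of $Z$, which vanishes on the branch locus and on the image of the boundary.

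A form $s$ of any level is a multivalued homogeneous function on $\CC^{d+1}$. It is bounded on the unit ball and unramified where $\Delta\neq0$. By Cauchy's estimates, $\Delta^{|\alpha|}\partial^\alpha s$ is bounded on the unit ball as well. It is therefore a form of the same level and of weight at most $w+C|\alpha|$.

The form $s$ vanishes to order $m$ along $Z'$ as soon as these forms vanish on $Z'$ for $|\alpha|<m$. It remains to use the bound $h^0(\mathcal M)\leq\deg\mathcal M+\dim Z'$, valid for an ample globally generated line bundle $\mathcal M$ on the closure of $Z'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

Let $B=(\log q)^C\geq\log q$ bound the complexity in Proposition \ref{prop:supply}. Let $w\leq B$ be the weight of the forms found there, and put $m\ceq\lceil B^3\rceil$. We construct an auxiliary form, show that it vanishes at many points, and descend it to $S$.

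\begin{proof}[Step 1]
Let $\ol H\subseteq\bK/\bK'$ be the image of $H\cap\bK_{\lambda_0}$. Its index is at least $q^c$, because $\dim H<\dim G_0$. (In case (\textit a) we use that the elements of $K_n$ are within $Ce^{-cn}$ of the identity: conjugation by a suitable element of $\cU^n$ expands any given vector of the Lie algebra by a factor of at least $ce^{cn}$.) Also $\Gamma$ has bounded index in $\bK/\bK'$, and $\ol H\Gamma=\bK/\bK'$ since $H\supseteq T_0$. For large $q$ we can therefore choose a union $\Theta$ of cosets $\ol H\theta$ whose density, in $\bK/\bK'$ and in $\Gamma$, lies between $\eta/2$ and $\eta\ceq m^{-2d-3}$.

With $\mathcal Y$ as in Lemma \ref{lem:schwarz}, consider the set
\[
\mathcal Z\ceq\mathcal Y\cdot H(F\otimes\A_f^p)\cdot\Theta\subseteq\Sh_{\bK'}(\bG).
\]
The homomorphism $h$ of Proposition \ref{prop:cm} factors through $\Res_{F|\Q}H$. So at level $\bK$, the set $\mathcal Y\cdot H(F\otimes\A_f^p)$ lies in the image of finitely many fixed Shimura varieties for this group. Passing to level $\bK'$ replaces them by covers of degree $\#\ol H$. Thus $\mathcal Z$ lies in subvarieties of total degree $O(\#\Theta)$ over fixed ones. By Lemma \ref{lem:jets}, vanishing to order $m$ on $\mathcal Z$ imposes $O(m^{2d+1}\#\Theta)$ conditions.

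The Galois group of a fixed finite extension of $k_v$ acts on $\mathcal Y$, modulo $K_p$, through $T(\A_f^p)$. It therefore preserves $\mathcal Z$, and the conditions are defined over that extension. Let $\Lambda=\Z_p^{\#\Gamma}$ be the module of linear combinations of the forms of Proposition \ref{prop:supply}. Those which vanish to order $m$ on $\mathcal Z$ form a saturated submodule $\Lambda_0$ of corank $O(m^{2d+1}\#\Theta)$. Hence
\[
\log[\Lambda:\Lambda_0+p^m\Lambda]\leq Cm^{2d+2}\eta\,\#\Gamma<\#\Gamma\cdot\log2.
\]
By the pigeonhole principle, $\Lambda_0+p^m\Lambda$ contains a nonzero $s$ with coefficients in $\{-1,0,1\}$. This form is defined over $k$ and is nonzero on $S'$.
\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 2]
Let $g\in\Sigma$ and $\theta\in\Theta$. If $s'\in\Lambda_0$, then $g\theta s'$ vanishes to order $m$ on $\mathcal Y$. Its supremum norm is at most $C^w$ by Proposition \ref{prop:bad}(\textit a). So Lemma \ref{lem:schwarz} gives
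\[
|s(xg\theta)|_v\leq C^we^{-cm}.
\]
By \eqref{eq:stable} and the choice of $\Theta$, the group $\mathfrak S$ permutes the numbers $s(xg\theta)$. As $\mathfrak S$ has bounded index, a proportion at least $c$ of the $p$-adic conjugates of each of them satisfy this bound.

On the other hand, by Lemma \ref{lem:size}, the denominator and all complex conjugates of $s(xg\theta)$ are at most $e^{CB^2}$. Since $m\geq B^3$, the product formula forces $s(xg\theta)=0$ for large $q$.
\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 3]
The norm $\prod_{\theta\in\Gamma}\theta s$ is a nonzero form on $S$ of weight $w\#\Gamma$. It vanishes to order at least $\frac12\eta\#\Gamma$ at every point of $x\Sigma$. Take its norm along a finite linear projection to $\mathbf P^d$ which is \'etale at these points.

We now use the theorem of Waldschmidt and Skoda \cite{wald}: if a nonzero polynomial of degree $a$ vanishes to order $b$ on a finite subset of $\mathbf P^d(\CC)$, then a nonzero polynomial of degree at most $da/b$ vanishes on that subset. Pulling back, we obtain a nonzero form on $S$ which vanishes on $x\Sigma$ and has weight at most $Cw/\eta\leq(\log q)^C$. For large $q$ this contradicts Proposition \ref{prop:zero}.
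\end{proof}

\section{Theorem \ref{thm:A}}\label{sec:main}

\subsection{Statement and proof}

We return to an arbitrary adjoint Shimura datum.

\begin{thm}\label{thm:main}
In the setting of \eqref{thing:rho}, if $M_{\ell_0}=G_{\Q_{\ell_0}}$ for one prime $\ell_0$, then $\Img(\rho)$ contains the image of a compact open subgroup of $G^{\mr{sc}}(\A_f)$.
\end{thm}

\begin{proof}
We consider a subgroup $M$ of $G$, over an algebraically closed field of characteristic $0$, in one of two cases.
\begin{enumerate}
\item $M=M_{\ell,\ol{\Q_\ell}}$ for a prime $\ell$.
\item For a nonprincipal ultrafilter on the primes, $M$ is the Zariski closure of the ultraproduct of the groups $\Img(\rho_\ell\bmod\ell)$, over the ultraproduct of the fields $\ol{\F_\ell}$.
\end{enumerate}
In case (\textit b), $M$ is defined by finitely many equations. So it is an ultraproduct of algebraic groups which contain the images modulo $\ell$ and have as many components as $M$. Steps 1--3 show that $M=G$ in both cases, and step 4 deduces the theorem.
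\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 1]
The $\rho_\ell$ are compatible, by \cite[\S2.3]{kisin17} for the $\Q$-simple factors of Abelian type and by \cite{KP} for the others. The Frobenius classes are Zariski-dense in $G/\!\!/G$ by the hypothesis at $\ell_0$, and they lie in the image of $M$. Hence $M$ has maximal rank, and $M^\circ$ is the product of its projections to the simple factors. So we may assume that $G$ is $\Q$-simple. If it is of Abelian type, then $M=G$ by \cite[Theorem A]{CK}. Otherwise we are in the situation of \S\S\ref{sec:padic}--\ref{sec:reductive}.
\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 2]
We show that $M$ lies in no proper parabolic subgroup. Otherwise the determinant on the nilpotent radical of its Lie algebra defines characters $\chi_\ell$ of $\Gal_k$.

In case (\textit a), $\chi_\ell$ is de Rham by \cite{LZ}, so it comes from an algebraic Hecke character $\psi$. In case (\textit b), the $\chi_\ell$ take values in $\ol{\F_\ell}{}^\times$. Their conductors away from $\ell$ are bounded, by (\ref{thing:models}.\textit a) and Proposition \ref{prop:bad}(\textit b). For large $\ell$ they occur in reductions of crystalline representations with bounded Hodge--Tate weights. So by \cite{FL}, on inertia above $\ell$ they are products of fundamental characters with bounded exponents. By \cite[Proposition 20]{serre}, infinitely many $\chi_\ell$ are reductions of one algebraic Hecke character $\psi$.

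Let $\alpha$ range over the nonzero sums of distinct roots, and put $Q(g,z)\ceq\prod_\alpha(z-\alpha(g))$. This polynomial in $z$ extends from a maximal torus to a class function on $G$ defined over $\Q$. By compatibility, in both cases
\[
Q\bigl(\rho_{\ell_0}(\Frob_v),\psi_{\ell_0}(\Frob_v)\bigr)=0
\]
for almost all $v$. The Zariski closure of the image of $(\rho_{\ell_0},\psi_{\ell_0})$ contains its commutator subgroup $G\times\{1\}$. So $Q(g,1)$ vanishes identically on $G$, which is false.
\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 3]
By step 2 and the Borel--Tits theorem, $M^\circ$ is reductive. Choose $v$ as in \eqref{thing:v}, with $p\neq\ell$ in case (\textit a), and normalize $x$ as in \eqref{thing:normalize}. A power of $\gamma$ gives a strongly regular element of $T\cap M^\circ$. Since $M^\circ$ has maximal rank, it contains $T$.

Suppose $M^\circ\neq G$. Its projection to some geometric simple factor is then a proper connected reductive subgroup containing $T_0$. If that subgroup is $T_0$ itself, enlarge it by one pair of opposite roots. We obtain one of finitely many groups $H$ as in \S\ref{sec:reductive}, into which a subgroup of $\Gal_k$ of index at most $[M:M^\circ]$ is mapped. In case (\textit b) this holds modulo infinitely many $\lambda$. In either case we contradict Theorem \ref{thm:key}. Hence $M=G$.
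\phantom{\qedhere}
\end{proof}

\begin{proof}[Step 4]
By case (\textit a), each $\Img(\rho_\ell)$ is Zariski-dense. Its Lie algebra is then an ideal of $\fg_{\Q_\ell}$ with nonzero image in every simple factor, so $\Img(\rho_\ell)$ is open.

For large $\ell$, Nori \cite[Theorems B and C]{nori} provides a connected group $N_\ell$ of bounded complexity, normalized by $\Img(\rho_\ell\bmod\ell)$, with the following properties. The subgroup of $N_\ell(\F_\ell)$ generated by elements of order $\ell$ lies in the image, and the quotient of the image by it has an Abelian subgroup of bounded index. By case (\textit b), every ultraproduct of the $N_\ell$ is normal in $G$ with Abelian quotient, hence equals $G$. So $\Img(\rho_\ell\bmod\ell)\supseteq G(\F_\ell)^+$ for almost all $\ell$.

The rest is standard. Let $\Delta$ be the preimage of $\Img(\rho)$ in $G^{\mr{sc}}(\A_f)$. Taking commutators shows that $\Delta$ has open projection at every prime, and surjects onto $G^{\mr{sc}}(\F_\ell)$ for large $\ell$. For large $\ell$, no simple factor of $G(\F_\ell)^+$ is a subquotient of the component of $\Delta$ at any other prime. So the subgroup of $\Delta$ supported at $\ell$ surjects onto $G(\F_\ell)^+$. For large $\ell$, the only closed subgroup of $G^{\mr{sc}}(\Z_\ell)$ which does so is the whole group. Hence $\Delta\supseteq\prod_{\ell>C}G^{\mr{sc}}(\Z_\ell)$. At the finitely many remaining primes, an open subgroup of the image of $\Delta$ is a product of pro-$\ell$ groups for distinct $\ell$, each of which is open. Therefore $\Delta$ is open.
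\end{proof}

\begin{thebibliography}{HKKP}\small

\bibitem[BST]{BST} B. Bakker, A. N. Shankar and J. Tsimerman, \textit{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

\bibitem[BD]{BD} G. Binyamini and C. Daw, \textit{Effective computations for weakly optimal subvarieties}, arXiv:2105.12760.

\bibitem[CK]{CK} A. Cadoret and A. Kret, \textit{Galois-generic points on Shimura varieties}, Algebra Number Theory 10 (2016).

\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \textit{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).

\bibitem[Col]{colmez} P. Colmez, \textit{Conducteur d'Artin d'une repr\'esentation de de Rham}, Ast\'erisque 319 (2008), 187--212.

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \textit{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

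\bibitem[ELV]{ELV} J. Ellenberg, B. Lawrence and A. Venkatesh, \textit{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).

\bibitem[FL]{FL} J.-M. Fontaine and G. Laffaille, \textit{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).

\bibitem[GK]{GK} A. Gabrielov and A. Khovanskii, \textit{Multiplicity of a Noetherian intersection}, in Geometry of differential equations, Amer. Math. Soc. Transl. 186 (1998).

\bibitem[GM]{GM} Z. Gardner and K. Madapusi, \textit{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.

\bibitem[Glu]{gluck} D. Gluck, \textit{Sharper character value estimates for groups of Lie type}, J. Algebra 174 (1995).

\bibitem[HKKP]{HKKP} J. Huryn, K. S. Kedlaya, C. Klevdal and S. Patrikis, \textit{Compatibility of $F$-isocrystals on adjoint Shimura varieties}, arXiv:2505.04492.

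\bibitem[HZ]{HZ} J. Huryn and Y. Zhang, \textit{Transport of Zariski density in compatible collections of $G$-representations}, arXiv preprint, November 2024.

\bibitem[Hyo]{hyodo} O. Hyodo, \textit{On the Hodge--Tate decomposition in the imperfect residue field case}, J. Reine Angew. Math. 365 (1986).

\bibitem[IKY]{IKY} N. Imai, H. Kato and A. Youcis, \textit{A Tannakian framework for prismatic $F$-crystals} and \textit{An integral analogue of Fontaine's crystalline functor}, preprints.

\bibitem[Ki1]{kisin06} M. Kisin, \textit{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).

\bibitem[Ki2]{kisin17} M. Kisin, \textit{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).

\bibitem[KMS]{KMS} M. Kisin, K. Madapusi Pera and S. W. Shin, \textit{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).

\bibitem[KP]{KP} C. Klevdal and S. Patrikis, \textit{Compatibility of canonical $\ell$-adic local systems on Shimura varieties}, arXiv:2303.03863.

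\bibitem[LP]{LP} M. Larsen and R. Pink, \textit{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. 107 (1992).

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \textit{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[MY]{MY} K. Madapusi and A. Youcis, \textit{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[MPT]{MPT} N. Mok, J. Pila and J. Tsimerman, \textit{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).

\bibitem[Nor]{nori} M. Nori, \textit{On subgroups of $\GL_n(\F_p)$}, Invent. Math. 88 (1987).

\bibitem[PST]{PST} J. Pila, A. N. Shankar and J. Tsimerman, \textit{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

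\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141 (1996).

\bibitem[Se1]{serre} J.-P. Serre, \textit{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem[Se2]{serre-mw} J.-P. Serre, \textit{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Wal]{wald} M. Waldschmidt, \textit{Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables, II}, Lecture Notes in Math. 578 (1977); see also the article of H. Skoda in the same volume.

\bibitem[XY]{XY} J. Xie and Z. Yang, \textit{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.

\end{thebibliography}

\end{document}
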